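\documentclass[11pt]{amsart}
\usepackage{amssymb,esint,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Generic pinning of curvature flow]{Generic pinning of curvature flow in periodic media and the critical regularity for minimal foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider forced mean curvature flow in a periodic medium in $\R^d$. For every $d\ge2$ and $\beta<1/d$ we show that an open and dense set of $C^{1,\beta}$ media pins interfaces in all directions, with a uniform threshold force. These media have no minimal foliation in any direction. This answers questions of Feldman and Morfe. For $d\ge3$ we also find the critical regularity near the homogeneous medium, which is $\beta=1/(d-1)$. Below it, arbitrarily small perturbations pin every direction. Above it, every small perturbation leaves minimal foliations in a set of directions of positive measure, although the medium need not be twice differentiable. The pinning construction builds on the dilute defect barriers of Feldman and Kim.
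\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns interfaces that move by surface tension through a periodic medium. In a homogeneous medium a flat front responds to any applied force, and every bounded drop shrinks. In a heterogeneous medium a front can be caught on the microstructure until the force passes a threshold. This is called pinning. It is expected to be typical. On the other hand, KAM theory shows that a very smooth and nearly homogeneous medium is foliated by minimal hypersurfaces in many directions, and fronts slide freely along such a foliation.

Our model is the surface energy $E_a(S)=\int_{\partial S}a\,d\mathcal H^{d-1}$, with $a:\T^d\to(0,\infty)$, and its forced gradient flow
\begin{equation}\label{e.flow}
V=-aH_a+F,\qquad H_a:=H+\partial_\nu\log a .
\end{equation}
Here $\nu$ is the outer normal, $V$ is the normal velocity, $H$ is the mean curvature (positive for balls), and $F$ is a constant force. Hypersurfaces with $H_a=0$ are called minimal.

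Feldman and Morfe \cite{FM} constructed a medium in $d=2$ that pins every direction, and suggested that this behavior should be generic. They could not exclude a $C^1$-open set of planar media with no pinning at all. They also proved that, generically in $C^0$ and $W^{1,p}$, the plane-like minimizers fail to foliate space in the rational directions. They asked whether the same holds in all directions and in stronger topologies.

We answer these questions in every dimension. We then determine, for $d\ge3$, the regularity at which generic pinning gives way to KAM theory near the homogeneous medium.

\subsection{Statement of main results and ideas}
Throughout, $n=d-1$.

\subsubsection{Generic pinning}
Pinning in all directions follows from the existence of one drop that cannot shrink.

\begin{definition}\label{d.total}
A medium $a\in C^1(\T^d;(0,\infty))$ is \emph{totally pinning} if there are $c>0$ and a compact set $S\supset[0,1]^d$ with $H_a\le-c$ on $\partial S$, in the viscosity sense of Section \ref{s.setting}.
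\end{definition}

\begin{theorem}\label{t.generic}
Let $d\ge2$ and $0\le\beta<1/d$. The totally pinning media form an open set in $C^1$, and every smooth medium is a $C^{1,\beta}$ limit of smooth totally pinning media. In particular they are open and dense in the $C^{1,\beta}$ closure of the smooth media.
\end{theorem}

\begin{corollary}\label{c.main}
Let $a$ be smooth and totally pinning.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $F_a,C_a>0$ such that, if $|F|\le F_a$, the level set solution $u$ of \eqref{e.flow} with bounded uniformly continuous data $u_0$ satisfies
\[\inf_{B(x,C_a)}u_0\le u(x,t)\le\sup_{B(x,C_a)}u_0\qquad\text{for all }x\in\R^d,\ t\ge0 .\]
So every direction is pinned, and the homogenized flow is stationary on every time scale.
\item In every direction, the lamination by strongly Birkhoff plane-like minimizers of $E_a$ has gaps.
\item The effective surface tension is non-differentiable at every direction that satisfies a rational relation.
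\end{enumerate}
\end{corollary}

The proof starts from an idea of Feldman and Kim \cite{FK}, who study contact lines on dilute periodic defects. They build a barrier from a corrector whose sources sit on the defects and are balanced by a uniform sink. Each defect absorbs its source, and the sink holds the interface against a uniform force. That force is the density of defects met by the interface, times the response of one defect.

In \cite{FK} the defects are given and the interface is nearly flat. We choose the interface first. It is a drop of large radius $R$ with $H_a\lesssim1/R$, and it projects to about $R^n$ sheets in $\T^d$. A defect that holds one sheet may push another the wrong way. We therefore put the sheets in general position and place thin defects only where no other sheet passes. A corrector of the above kind moves the whole load onto these defects. A defect of thickness $h$ and slope $1/R$ costs $R^{-1}h^{-\beta}$ in $C^{1,\beta}$. In general there is room for $h\approx R^{-d}$. In the homogeneous medium the sheets can be spread evenly, and there is room for $h\approx R^{-n}$.

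\subsubsection{The critical regularity}
This last count is optimal.

\begin{theorem}\label{t.critical}
Let $d\ge3$ and $0<\beta<1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\beta<1/(d-1)$, there are smooth totally pinning media with $\|a-1\|_{C^{1,\beta}}$ arbitrarily small.
\item If $\beta>1/(d-1)$ and $\|a-1\|_{C^{1,\beta}}\le\delta_0(d,\beta)$, then the following holds for a set of slopes $\alpha\in\R^n$ of positive measure. There is $U\in C^1(\R^n\times\R)$, with $U(x,t)-t$ periodic and $\frac12\le\partial_tU\le2$, such that all the graphs $x\mapsto U(x,\alpha\cdot x+\theta)$, $\theta\in\R$, are minimal.
\end{enumerate}
\end{theorem}

In (ii) the medium is not totally pinning, since some leaf would touch $S$ from outside. Moreover the leaves with $\dot\theta=F/2$ are barriers that drive fronts of slope $\alpha$ at nonzero speed for every $F\ne0$. In the physical dimension $d=3$ the threshold is $C^{1,1/2}$.

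The proof of (ii) shows that there is not enough room in $\T^d$ to place a defect for every slope. Its main step is Proposition \ref{p.averaging}: a function of frequency about $K$ has small averages along the leaves of most slopes. For hyperplanes this is Plancherel's identity. Our leaves are curved and depend roughly on the slope, so we prove it by induction on the length of the leaves.

\subsection{Comparison with previous literature}

\subsubsection*{Pinning}
For the semilinear graph model see Dirr and Yip \cite{DY}. For \eqref{e.flow}, the example in \cite{FM} is planar and close to $1$ in $C^0$. Novaga and Valdinoci \cite{NV} found closed stationary curves for planar flows after $L^1$-small changes of a periodic forcing. A $C^1$-small perturbation exerts only a small force, so our drop must be much larger than the period. This is why its sheets compete for space. The corrector in \cite{FK} has its origin in perforated domain theory \cite{CM}. We use the idea of \cite{FK}, but none of its theorems.

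\subsubsection*{Gaps in minimal laminations}
Plane-like minimizers were constructed by Moser \cite{Mo1} and by Caffarelli and de la Llave \cite{CL}. Bangert \cite{Ba} gave examples with gaps. The relation between gaps and the surface tension is established in \cite{AB,CGN}. On $\T^2$, metrics with no minimal foliation are known to be dense in $C^1$ \cite{Ru} and in $C^{1,\beta}$ for $\beta<1/3$ \cite{PR}. Theorem \ref{t.generic} gives $\beta<1/2$ there. For $d\ge3$ the best genericity result we know is that of \cite{FM}. Related destruction results for twist maps, Hamiltonian systems and lattice models are in \cite{He,CW,SW}.

\subsubsection*{Stability of foliations}
Moser \cite{Mo2} proved that a foliation of given Diophantine slope survives perturbations that are small with many derivatives. We know of no earlier persistence result below $C^2$. The price in Theorem \ref{t.critical}(ii) is that the surviving slopes depend on $a$. We use the Lagrangian form of KAM theory from \cite{Mo2,SZ}. As in P\"oschel \cite{Po}, each step solves a truncated nonlinear equation by a fixed point argument. Proposition \ref{p.averaging} is a relative of velocity averaging \cite{GLPS} and of the Radon transform bounds in \cite{OS}.

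\subsection{Open questions}

\subsubsection*{General media}
We prove density near an arbitrary medium only for $\beta<1/d$. For $d\ge3$ density fails when $\beta>1/(d-1)$. We expect it to hold for all $\beta<1/(d-1)$.

\subsubsection*{The endpoint}
Both parts of Theorem \ref{t.critical} lose small powers, and neither covers $\beta=1/(d-1)$.

\section{Setting and consequences of total pinning}\label{s.setting}

Let $S$ be closed and $x\in\partial S$. We say that $H_a\le c$ at $x$ if $H_a(\partial D)(x)\le c$ for every $C^2$ domain $D$ with $x\in\partial D$ and $S\subset\overline D$ near $x$. For smooth $S$ this is the classical inequality. Since $H_{ae^b}=H_a+\partial_\nu b$, total pinning is an open condition in $C^1$.

Let $a$ and $f$ be smooth with bounded derivatives. Local minimizers $E$ of $E_a(E)-\int_Ef$ are almost minimizers of perimeter. We take them closed, and use the following standard facts \cite{Ta,Ma,CL}. The constants depend only on $a$ and the bounds on $f$.
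\begin{enumerate}[label=(R\arabic*)]
\item For $x\in\partial E$ and $r\le1$, the area of $\partial E\cap B(x,r)$ is comparable to $r^n$. Both $E\cap B(x,r)$ and $B(x,r)\setminus E$ contain a ball of radius $cr$.
\item Almost minimizers form a locally compact class. Along a convergent sequence of our minimizers, the boundaries converge in Hausdorff distance, and they are uniformly smooth near regular points of the limit.
\item The singular set is closed and has dimension at most $d-8$. A point with a tangent ball on one side is regular. At regular points $aH_a=f$.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{c.main}]
(i) Take $F_a=c\min a$ and $C_a>\operatorname{diam}S$. Given $x$, choose $k\in\Z^d$ with $x\in S+k$. Consider the function equal to $\min_{S+k}u_0$ on $S+k$ and to $\inf u_0$ elsewhere. It is a stationary subsolution below $u_0$, so the comparison principle \cite{Gi} gives the lower bound. For the upper bound replace $(u,F)$ by $(-u,-F)$.

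(ii) The parallel set $S_s=S+\overline{B_s}$ is a union of translates of $S$. Hence, for some $s_0>0$, we have $H_a\le-c/2$ on $\partial S_s$ when $s\le2s_0$. A minimizer that contains $S_{s_0}$ must contain $S_{2s_0}$. Otherwise some $S_s$ would touch it from inside, at a point that is regular by (R3) and has $H_a=0$.

The strongly Birkhoff minimizers of a given direction are nested \cite{CGN}. By (R1), each one that does not contain $S_{s_0}$ misses a ball of fixed radius inside $S_{2s_0}$. By nesting and compactness, they all miss one common ball. That ball lies inside all the other minimizers, so it meets no leaf.

(iii) By \cite{CGN}, the surface tension is differentiable at a direction satisfying a rational relation if and only if these minimizers foliate space.
\end{proof}

\section{Pinning a nearly stationary drop on dilute defects}\label{s.defects}

In this section we fix a smooth medium $a$ and perturb it so that a given drop with small $H_a$ becomes pinned. Below $C_*=C_*(d)$ is a large constant.

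\begin{definition}\label{d.nearly}
Compact sets $S=S_\lambda\supset[-1,2]^d$, with $\lambda\to0$, are \emph{nearly stationary with multiplicity} $m=m(\lambda)\lesssim\lambda^{-n}$ if the following holds for some closed sets $\Gamma\subset\partial S$ and some fixed $r_0\in(0,\frac1{10})$.
\begin{enumerate}[label=(\alph*)]
\item For $x\in\Gamma$, the set $S\cap B(x,r_0)$ is a smooth subgraph, with all derivatives bounded independently of $\lambda$.
\item $H_a\le\lambda$ on $\partial S$, and $H_a\le-C_*\lambda$ on $\partial S\setminus\Gamma$.
\item $\partial S$ meets $O(\lambda^{-n})$ unit lattice cubes. Every point lies within distance $\lambda$ of at most $m$ of the sets $\partial S+k$, $k\in\Z^d$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p.defects}
In this situation let $\ep>0$ and $h=\lambda^{1+\ep}/m$. For small $\lambda$ there is $b\in C^\infty(\T^d)$ such that $ae^b$ is totally pinning and $\|b\|_{C^{1,\beta}}\lesssim\lambda h^{-\beta}$ for $0\le\beta\le1$.
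\end{proposition}

The defects will have thickness $h$. The corrector will act on the scale $\ell=c_1(h/\lambda)^{1/2}$, where $c_1=c_1(d)$ is small. Note that $h\ll\ell\le\lambda^{\ep/2}$.

\subsection{General position}
Let $\Gamma_+$ be the set of points of $\partial S$ within distance $r_0/100$ of $\Gamma$. For a small function $\xi$ supported within $r_0/5$ of $\Gamma$, primes denote images under the normal displacement $y\mapsto y+\xi(y)\nu(y)$. We call $y\in\Gamma_+'$ \emph{private} if $\operatorname{dist}(y+k,\Gamma_+')>10h$ for all $k\in\Z^d\setminus\{0\}$.

\begin{lemma}\label{l.private}
There is such a $\xi$, with all derivatives $O(\lambda)$, which changes $H_a$ by at most $\lambda$ and has the following property. For every $x\in\Gamma'$, the private points in $B(x,3\ell)$ have area at least $c(d)\ell^n$.
\end{lemma}

We use the Lov\'asz local lemma in the following form, a special case of \cite[Theorem 1.1]{HSS}. Consider finitely many independent variables and finitely many events, each determined by at most $N_0$ of the variables. Suppose that, for each variable, the probabilities of the events involving it sum to at most $p_0(N_0,N_1)$. Then the event $\mathcal G$ that none occurs has positive probability. Moreover $\mathbb E[X\mid\mathcal G]\le2\mathbb EX$ for every $X\ge0$ determined by at most $N_1$ variables.

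\begin{proof}[Proof of Lemma \ref{l.private}]
Let $(x_i)$ be a maximal $r_0/100$-separated subset of $\Gamma$. Let $\chi_i$ be a cutoff equal to $1$ on $B(x_i,r_0/20)$ and supported in $B(x_i,r_0/10)$. Set
\[\xi(y)=c_0\lambda\sum_i\chi_i(y)\big(p_i+q_i\cdot(y-x_i)\big),\]
where the $(p_i,q_i)$ are independent and uniform in $[-1,1]^{1+d}$. For small $c_0$ we have $|\xi|\le\lambda/4$, and $H_a$ changes by at most $\lambda$. At any $y\in\partial S$ within $r_0/50$ of $\Gamma$, the law of $\xi(y)$ has density $O(\lambda^{-1})$, and the law of $(\xi(y),\nabla_{\partial S}\xi(y))$ has density $O(\lambda^{-d})$.

Let $x$ range over a maximal $\ell$-separated subset of $\Gamma$, and put $Q_x=\partial S\cap B(x,\ell)$. For $k\ne0$ let $f_{x,k}$ be the fraction of points $y\in Q_x$ with $\operatorname{dist}(y'+k,\Gamma_+')\le10h$. It suffices to achieve $\sum_kf_{x,k}\le1/2$ for all $x$.

Condition on the variables near $x$. The $f_{x,k}$ are then independent, because they involve only variables near $x+k$. For a given $y$, at most $m$ values of $k$ can contribute, each with probability $O(h/\lambda)$. Thus the conditional means of the $f_{x,k}$ sum to $O(\lambda^\ep)$, and for every $N$,
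\begin{equation}\label{e.moment}
\sum_{k_1,\dots,k_N\text{ distinct}}\mathbb E[f_{x,k_1}\cdots f_{x,k_N}]\le(C\lambda^\ep)^N .
\end{equation}
Fix $N$ so that $\lambda^{\ep N}$ times the number of points $x$ tends to zero.

\emph{Step 1: tangencies.} Let $A_{x,k}=\{f_{x,k}\ge1/(4N)\}$. On this event the signed distance $\phi(y)$ from $y'+k$ to $\partial S'$ is uniformly smooth on $Q_x$. It is therefore within $h$ of a polynomial of bounded degree. A polynomial of bounded degree is controlled on a ball by its values on any fixed fraction of the ball \cite{BG}. Hence $|\phi|+\ell|\nabla\phi|\lesssim h$ on $Q_x$.

Given the variables near $x$, this prescribes $\xi$ up to $O(h)$, and $\nabla_{\partial S}\xi$ up to $O(h/\ell)$, at the projection of $x'+k$ to $\partial S$. Therefore
\[\mathbb P(A_{x,k})\lesssim\frac h\lambda\Big(\frac h{\lambda\ell}\Big)^n\lesssim\frac h\lambda\,\ell^n .\]
Moreover $A_{x,k}$ is empty unless all of $Q_x+k$ is within $\lambda$ of $\partial S$ and nearly parallel to it. By (c), each $x$ occurs in at most $m$ nonempty events. Also by (c), the projections to $\partial S$ of the corresponding sets $Q_x+k$ have overlap $O(m)$. Each projection has area $\gtrsim\ell^n$. So a given variable occurs in $O(m\ell^{-n})$ nonempty events, of total probability $O(\lambda^\ep)$, and the local lemma applies.

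\emph{Step 2: the remaining crossings.} Suppose that $\mathcal G$ holds and $\sum_kf_{x,k}>1/2$. Removing any $N$ terms leaves a sum of at least $1/4$. Hence the sum of products in \eqref{e.moment} is at least $4^{-N}$. Each product involves boundedly many variables. By the local lemma and Markov's inequality, this has probability at most $2(4C\lambda^\ep)^N$ given $\mathcal G$. A union bound over $x$ finishes the proof.
\end{proof}

\subsection{The cell problem and the defects}

\begin{proof}[Proof of Proposition \ref{p.defects}]
Apply Lemma \ref{l.private} and drop the primes. Now $H_a\le2\lambda$ on $\partial S$, and $H_a\le(1-C_*)\lambda$ off $\Gamma$. In this proof $c$ and $C$ depend only on $d$.

Let $\Pi$ be the set of private points within $3\ell$ of $\Gamma$. Choose a smooth cutoff $0\le\chi\le1$ on $\partial S$, equal to $1$ on $\Pi$, supported within $h$ of $\Pi$, and with $|\nabla^j\chi|\le Ch^{-j}$ for $j\le2$. Put $f=A\lambda\chi$, with $A=A(d)$ large.

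Let $\eta_\ell$ be a smooth radial probability density on $\R^n$, supported in $B_{5\ell}$ and at least $c\ell^{-n}$ on $B_{4\ell}$. Let $\Phi$ be the fundamental solution. The kernel $G_\ell=\Phi-\Phi*\eta_\ell$ is supported in $B_{5\ell}$ and solves the cell problem
\[-\Delta G_\ell=\delta_0-\eta_\ell .\]
Split $f=\sum f_i$ by a partition of unity at scale $\ell$. Define $w=\sum G_\ell*f_i$ and $g=\sum\eta_\ell*f_i$, computing each convolution in coordinates on a tangent plane near $\operatorname{supp}f_i$. The standard kernel bounds give
\[|w|\le C\lambda\ell^2\le h/2,\qquad|\nabla w|\le C\lambda\ell,\qquad|\nabla^2w|\le C\lambda\log(\ell/h),\]
provided $c_1$ is small. Consequently $-\Delta_{\partial S}w=f-g+o(\lambda)$. We have $g\ge0$, and by Lemma \ref{l.private} we have $g\ge4\lambda$ on $\Gamma$ if $A$ is large. Displace $\partial S$ along its normal by $w$, and call the new set $\tilde S$. At corresponding points,
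\[H_a(\partial\tilde S)=H_a(\partial S)+f-g+o(\lambda).\]

The defects now absorb $f$. Take $\psi\in C_c^\infty(-1,1)$ with $\psi(t)=t$ for $|t|\le1/2$, and set
\[b_0(y+t\nu(y))=-f(y)\,h\,\psi(t/h),\qquad b=\sum_{k\in\Z^d}b_0(\cdot+k).\]
By privacy, the summands have disjoint supports, and those with $k\ne0$ vanish within $h$ of $\Gamma_+$. Hence $|\nabla^jb|\le C\lambda h^{1-j}$ for $j\le2$, which gives the bound in $C^{1,\beta}$.

On the part of $\partial\tilde S$ over $\Gamma$ we have $\partial_\nu b=-f+o(\lambda)$, so $H_{ae^b}\le2\lambda-g+o(\lambda)\le-\lambda$. Elsewhere $H_{ae^b}\le(1-C_*+C)\lambda\le-\lambda$, if $C_*$ is large. Since $\tilde S\supset[0,1]^d$, the proof is complete.
\end{proof}

\section{Construction of nearly stationary drops}\label{s.drops}

In this section we prove Theorem \ref{t.generic} and Theorem \ref{t.critical}(i).

\subsection{A general medium}
We begin with a lemma for the singular set, which is needed only if $d\ge8$. Riesz kernels are a classical tool for this purpose, see \cite{HL}. Let $\tr_-X$ be the least trace of a symmetric matrix $X$ on a hyperplane.

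\begin{lemma}\label{l.riesz}
Let $d\ge8$, and let $\Sigma\subset[0,1]^d$ be compact with $\mathcal H^{d-7}(\Sigma)=0$. For all $M,\epsilon>0$ there is $G\in C_c^\infty((-1,2)^d)$ with $\|G\|_{C^1}\le\epsilon$, $\tr_-D^2G\ge-\epsilon$ everywhere, and $\tr_-D^2G>M$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $s=d-7$ and $g(x)=-(1+|x|^2)^{-(s+1)/2}$. A direct computation gives $\tr_-D^2g\ge3(s+1)(1+|x|^2)^{-(s+3)/2}$.

Given $\rho>0$, cover $\Sigma$ by finitely many dyadic cubes $Q_i$, with centers $x_i$ and sides $r_i$, such that $\sum r_i^s\le\rho^s$. By merging cubes we may assume that $\sum_{Q_i\subset Q}r_i^s\le r^s$ for every dyadic cube $Q$ of side $r$. Put $G_0=\sum r_i^2g((x-x_i)/r_i)$. Then $\tr_-D^2G_0$ is nonnegative, and it is at least $c(d)$ on $\Sigma$. Grouping the terms by the size $t$ of $r_i+|x-x_i|$, we get
\[|G_0|+|\nabla G_0|\lesssim\sum_{t\text{ dyadic}}\min(t,\rho)^3(t^{-1}+t^{-2})\lesssim\rho .\]
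Multiply $G_0$ by $2M/c(d)$ and by a fixed cutoff, and take $\rho$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.generic}]
Openness was noted in Section \ref{s.setting}. For smooth $a$ we construct nearly stationary sets with $m\approx\lambda^{-n}$. Proposition \ref{p.defects} then gives $\|b\|_{C^{1,\beta}}\lesssim\lambda^{1-\beta(d+\ep)}$, which tends to zero if $\ep$ is small.

\emph{Step 1: a minimizer.} Fix a smooth $g$ with $|g|\le1$, $g=1$ on $B_1$ and $g=-1$ outside $B_2$. For large $R$ let $\mu=C_0/R$, and let $E$ minimize $E_a(E)-\mu\int_Eg(x/R)\,dx$ among sets of finite volume. A minimizer exists by the direct method. If $C_0$ is large, $B_R$ has energy at most $-R^n$. Hence $|E|\gtrsim R^d$, while the perimeter of $E$ is $O(R^n)$. By (R1), $\partial E$ meets $O(R^n)$ lattice cubes. So $E$ is bounded, and after a lattice translation it contains $[-1,2]^d$. By (R3), $H_a\le C\mu$ on $\partial E$.

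\emph{Step 2: the singular set.} Given $M$, we claim that there is a function $G$ on $\R^d$ with
\[|G|\le\tfrac12,\qquad|\nabla G|\le1,\qquad\tr_-D^2G\ge-1,\]
such that every $x\in\partial E$ is of one of two kinds. Either $\tr_-D^2G(x)\ge M$, or $\partial E$ is a uniformly smooth graph in $B(x,r_1)$. Here $r_1$ and all derivative bounds, including those of $G$, are independent of $R$.

For $d\le7$ take $G=0$ and use (R2). Otherwise let $E_0$ be any limit of lattice translates of the sets $E$. Apply Lemma \ref{l.riesz}, with $M+1$ and a small $\epsilon(d)$, to its singular set in $[0,1]^d$. By (R2) the resulting function serves, in that cube, for all translates near $E_0$. Finitely many such neighborhoods suffice. Choose one function for each lattice cube and add them.

\emph{Step 3: a sup-convolution.} As in \cite{CS}, we use balls of variable radius. Let $w=\mu(1+G)$ and $S=\bigcup_{x\in E}\overline{B(x,w(x))}$. Suppose that $D$ touches $S$ from outside at $y=x+w(x)e$, where $x\in\partial E$. The normal of $D$ at $y$ is $e$, and its principal curvatures are at most $2/\mu$. In seeking an upper bound for $H_a(\partial D)$ we may assume $H_a(\partial D)\ge-1$. Then all the curvatures are $O(1/\mu)$.

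The domain $D'=\{z:z+w(z)e\in D\}$ touches $E$ from outside at $x$. With $e$ vertical, write $D=\{z_d<\phi(z')\}$, so that $D'=\{z_d+w(z)<\phi(z')\}$. Differentiating gives
\[H(\partial D)(y)\le|e+\nabla w|\,H(\partial D')(x)-\tr_-D^2w(x)+C|\nabla w|^2/\mu .\]
Since $H_a(\partial D')(x)\le C\mu$, we obtain
\[H_a(\partial D)(y)\le\mu\big(C_1-\tr_-D^2G(x)\big),\]
with $C_1$ independent of $M$. Take $\lambda=(C_1+1)\mu$ and $M=C_1+C_*(C_1+1)$. Let $\Gamma$ be the closure of the set of $y\in\partial S$ that arise from a point $x$ of the second kind. Near $\Gamma$ the boundary is a uniformly smooth envelope of spheres. Thus Definition \ref{d.nearly} holds.
\end{proof}

\subsection{The homogeneous medium}

\begin{proof}[Proof of Theorem \ref{t.critical}(i)]
On $\partial B_R$ choose cutoffs $\psi_j$ at scale $R^{1/2}$, with bounded overlap, such that the sets $\{\psi_j=1\}$ cover the sphere. Let $S$ be the radial subgraph of $R+\sum t_j\psi_j$, where the $t_j$ are independent and uniform in $[0,1]$. Then $H\le\lambda:=C/R$, and we take $\Gamma=\partial S$.

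Fix $x$, and count the points of $x+\Z^d$ within radial distance $4\lambda$ of $\partial S$. There are $O(R^n)$ candidates, and each is counted with probability $O(1/R)$. Group them by the caps $\{\psi_j=1\}$. Each group has $O(R^{n/2})$ points, and the groups split into boundedly many independent families. By Bernstein's inequality the count is $O(R^{n-1}+R^{n/2}\log R)$ with probability at least $1-R^{-d-1}$.

Take a union bound over a $\lambda$-net of points $x\in\T^d$. Since $n\ge2$, some $S$ has multiplicity $m\lesssim R^{n-1}\log R$. Proposition \ref{p.defects} now gives $\|b\|_{C^{1,\beta}}\lesssim\lambda^{1-\beta(n+2\ep)}$, which tends to zero for small $\ep$.
\end{proof}

\section{Approximate foliations}\label{s.local}

The rest of the paper proves Theorem \ref{t.critical}(ii). In this section we set up an induction and study minimal graphs near an approximate foliation. Section \ref{s.averaging} selects the good slopes, and Section \ref{s.iteration} closes the induction.

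\subsection{Set-up}
Let $n\ge2$ and $\beta=1/n+\ep<1$. We choose, in this order: $\eta$ small, $M$ large, $\gamma$ small, $\delta$ small, $K_0$ large, and $\|a-1\|_{C^{1,\beta}}$ small. A constant $C$ in an exponent depends only on $d$. Implicit constants may depend on $\eta$, $M$ and $\gamma$. We write $\delta'$ for quantities that tend to zero with $\delta$.

Set $K_j=K_0^{(1+\eta)^j}$ and $\sigma_j=1/K_j$. At level $j$ we write $K$ and $\sigma$. A quantity is \emph{negligible} if it is $O(K^{-N})$ for every $N$, uniformly in $j$ and $K_0$. The \emph{strip} $\varrho$ is the set $\{|\operatorname{Im}Z|\le\varrho\}$, where $Z=(x,t)\in\mathbb C^n\times\mathbb C$.

Let $a_0=1$. For $j\ge1$ let $a_j$ be a smooth Fourier truncation of $a$ at frequency $K_j$. Then $|a_j-1|\le\delta$ on the strip $100\sigma_j$. The difference $a_{j+2}-a_{j+1}$ is a sum of $O(\log K)$ real \emph{dyadic pieces} $P$, with $\|P\|_\infty\lesssim K^{-1-\beta}$ and
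\begin{equation}\label{e.piece}
\operatorname{supp}\hat P\subset\{\tfrac1{4h}\le|k|\le\tfrac1h\},\qquad K^{-1-3\eta}\le h\lesssim K^{-1-\eta}.
\end{equation}

For a slope $|\alpha|<\delta$ put $D=\nabla_x+\alpha\partial_t$. Its symbol at $k=(k',k_d)$ is $2\pi i\xi_k$, where $\xi_k=k'+k_d\alpha$. Let $W(q)=\sqrt{1+q\cdot q}$. If $U-t$ is periodic, the \emph{leaves} of $U$ are the graphs $x\mapsto U(x,\alpha\cdot x+\theta)$. Its \emph{residual} for a coefficient $P$ is
\begin{equation}\label{e.residual}
\cE[U,P]=D\cdot\big(P(x,U)\nabla W(DU)U_t\big)-\partial_t\big(P(x,U)W(DU)\big).
\end{equation}
This is linear in $P$ and has mean zero. It equals $U_t$ times the Euler--Lagrange operator of $\int P(x,u)W(\nabla u)$, evaluated on the leaves.

We will construct sets of slopes $G_0\supset G_1\supset\cdots$, and real analytic functions $U_j=U_j^\alpha$ for $\alpha\in G_j$, with $U_0=t$. On the strip $\sigma_j$ they will satisfy:
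\begin{enumerate}[label=(G\arabic*)]
\item $|U_j-t|+|\nabla U_j-e_d|\le\delta$, and $\cE[U_j,a_j]$ is negligible;
\item $|U_j-U_{j-1}|\le K_j^{-1-\ep/4}$, if $j\ge1$;
\item $|U_j^\alpha-U_j^{\alpha'}|\le K_j^B|\alpha-\alpha'|$ for $\alpha,\alpha'\in G_j$, where $B=\eta^{-2}$.
\end{enumerate}
In this section and the next we assume these properties up to level $j$.

Write a graph as $u(x)=U(Z_w)$, where $Z_w=(x,\alpha\cdot x+\theta+w(x))$. We call this the \emph{chart} of $U$. The Lagrangian of $w$ is $L(Z_w,\nabla w)$, with $L(Z,q)=P(x,U)W(DU+U_tq)$. Set
\[Q(Z,q)=L(Z,q)-L(Z,0)-L_q(Z,0)\cdot q .\]
The part of $L$ that is affine in $q$ contributes only the residual. So the Euler--Lagrange operator for $w$ is
\begin{equation}\label{e.normal}
\cE[U,P](Z_w)+\dv\big(Q_q(Z_w,\nabla w)\big)-Q_t(Z_w,\nabla w).
\end{equation}
For $U=U_j$, $P=a_j$ and complex $|q|\le20\delta$, we have on the strip $\sigma/2$
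\begin{equation}\label{e.Q}
|Q_{qq}-I|\lesssim\delta,\qquad|Q_q-q|\lesssim\delta|q|,\qquad|Q_t|\lesssim\delta|q|^2/\sigma .
\end{equation}
Each further derivative in $Z$ costs a factor $C/\sigma$. We call $w$ a \emph{solution} if \eqref{e.normal} vanishes for this choice, that is, if $u$ is minimal for $a_j$.

\subsection{Improvement of flatness and transversality}

\begin{lemma}\label{l.harmonic}
Let $w$ be real in $B_{2R}$, with $|w|\le A\le\sigma$, $|\nabla w|\le10\delta$ and $|\dv Q_q-Q_t|\le\delta A/R^2$. Then $w$ is within $\delta'A$ of a harmonic function in $B_R$. Also, for $x\in B_R$ and $t\le R/2$,
\[\fint_{B(x,t)}|\nabla w|^2\lesssim(R/t)^{\delta'}A^2/R^2 .\]
\end{lemma}

\begin{proof}
Since $A|Q_t|\lesssim\delta|\nabla w|^2$, the Caccioppoli inequality holds. On any ball, the harmonic replacement $z$ satisfies $|w-z|\le2A$. Testing with $w-z$ gives
\[\fint|\nabla(w-z)|^2\lesssim\delta\Big(\fint|\nabla w|^2+A^2/R^2\Big).\]
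So halving the radius multiplies the last bracket by at most $1+C\sqrt\delta$. This proves the second claim, and with it a H\"older bound. Interpolating that bound with the $L^2$ bound for $w-z$ on $B_{3R/2}$ proves the first.
\end{proof}

We will use the following iteration twice. Let $e(x_0)=0$. Call $e$ \emph{flat at scale $\rho$ with slope $p$} if $|e-p\cdot(x-x_0)|\le\sqrt{\delta'}|p|\rho$ in $B(x_0,\rho)$. Suppose in addition that $e$ is within $\delta'\sup_{B(x_0,\rho)}|e|$ of a harmonic function in $B(x_0,\rho/2)$. Taylor expansion of that harmonic function shows that $e$ is flat at scale $c(n)\rho$, with a slope $p'$ such that $|p'-p|\le C\sqrt{\delta'}|p|$. Over a range of scales of ratio $K^C$, the size of the slope therefore changes by a factor of at most $K^{\gamma/2}$.

\begin{lemma}\label{l.transversal}
Let $\alpha,\alpha'\in G_j$ with $\vartheta=|\alpha-\alpha'|\ge K^{-10}$. Let $u$ and $u'$ be leaves of $U_j^\alpha$ and $U_j^{\alpha'}$ with $u(x_0)=u'(x_0)$. Then, for $K^{-2}\le\rho\le K^2$,
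\[K^{-\gamma}\vartheta\rho\le\sup_{B(x_0,\rho)}|u-u'|\le K^\gamma\vartheta\rho .\]
\end{lemma}

\begin{proof}
By (G1), $e=u-u'$ is flat with slope $\alpha-\alpha'$ at scale $K^{11}$. It suffices to verify the harmonic approximation whenever $A:=\sup_{B(x_0,\rho)}|e|\ge K^{-20}$.

Let $i\le j$ be the largest index with $A\le\sigma_i/10$, or $i=0$ if there is none. If $i<j$, then $A>\sigma_{i+1}/10$. By (G2), replacing both leaves by those of level $i$ changes $e$ by at most $\delta A$.

Suppose first that $i=0$ or $\rho\ge K_i^{B+1}$. By (G1) and (G3), the level $i$ difference equals $l+O(\delta\sup|l|)$ on the ball, where $l$ is affine with slope $\alpha-\alpha'$. So $l$ is the required approximation.

Otherwise the level $i$ residuals are much smaller than $\delta A/\rho^2$. Write the second leaf as a function $w$ in the chart of the first. Then $e=-w+O(\delta A)$, and Lemma \ref{l.harmonic} applies at level $i$.
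\end{proof}

\subsection{Finite dimensional families of solutions}
Let $h$ be as in \eqref{e.piece}, and let $\sigma/2\le R\le K^2$. Take $p=4n/\gamma$. For $h\le t\le R$ define
\[\|w\|_t=\Big(\fint_{B_t}\big(|w|+t|\nabla w|+th|\nabla^2w|\big)^p\Big)^{1/p}.\]
Sobolev's inequality gives $|w|\lesssim\|w\|_R$ and $|\nabla w|\lesssim K^\gamma\|w\|_R/R$. Put $\varpi=\sigma K^{-3\gamma}$. Let $\mathcal H_m$ be the space of harmonic polynomials of degree at most $m$. Part (iii) below is a perturbative form of large scale polynomial approximation, compare \cite{AL,Mc}.

\begin{lemma}\label{l.family}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $w,w'$ be real solutions in $B_{2R}$, bounded by $\varpi K^{-2\gamma}$, with gradients bounded by $10\delta$. Then $\|w\|_R\lesssim K^\gamma\sup|w|$ up to a negligible error, and $\|w-w'\|_R\lesssim K^\gamma\sup|w-w'|$.
\item For complex $\phi$ with $\|\phi\|_R\le\varpi$, there is a unique solution $w[\phi]$ of norm at most $C\varpi$ that equals $\phi$ on $\partial B_R$. It is holomorphic in $\phi$, and $w[0]$ is negligible.
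\item Let $m\in\{1,M\}$ and $h\le\rho\le R$. Let $w,w'$ be real solutions in $B_R$ of norm at most $c\varpi$. There is $H\in\mathcal H_m$ with
\[\|H\|_R+(R/\rho)^{m+1/2}\,\big\|w-w[w'+H]\big\|_\rho\lesssim\|w-w'\|_R .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write the equation as $\Delta w=\cN(w)$. Let $w,w'$ have norm $O(\varpi)$, and put $e=w-w'$. Then
\[\cN(w)-\cN(w')=\dv F+g,\qquad F=A_1\nabla e+A_2e,\qquad g=A_3\cdot\nabla e+A_4e .\]
By \eqref{e.Q}, the coefficients $A_1$, $RA_2$, $RA_3$ and $R^2A_4$ are $O(\delta)$ in the scale invariant $W^{1,p}$ norm on every ball of radius $h$. This is an algebra norm. Hence, for $h\le t\le R$,
\begin{equation}\label{e.lip}
\Big(\fint_{B_t}\big(t|F|+th|\nabla F|+t^2|g|\big)^p\Big)^{1/p}\lesssim\delta\|e\|_t .
\end{equation}

(i) Lemma \ref{l.harmonic} and the Schauder estimates at scale $h$ bound $R|\nabla w|+Rh|\nabla^2w|$ pointwise by $CK^\gamma\sup|w|$, up to a negligible error. The difference $e$ then solves the linear equation above, and the same argument applies to it.

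(ii) Let $S_0$ be the Dirichlet inverse of $\Delta$ on $B_R$. By \eqref{e.lip} and the $W^{1,p}$ and $W^{2,p}$ estimates, $S_0\cN$ has Lipschitz constant $O(\delta)$ for $\|\cdot\|_R$. The contraction principle gives the claim.

(iii) Let $|e|_*=\sup_{\rho\le t\le R}(R/t)^{m+1/2}\|e\|_t$. Decompose $F$ and $g$ by a dyadic partition of unity into pieces supported where $|x|\approx t_k$, and an innermost piece in $B_{2\rho}$. Let $v_k=S_0(\dv F_k+g_k)$. By \eqref{e.lip},
\[\|\nabla v_k\|_{L^p(B_R)}+h\|\nabla^2v_k\|_{L^p(B_R)}\lesssim t_k^{n/p-1}s_k,\qquad s_k:=\delta(t_k/R)^{m+1/2}|e|_* .\]
Subtract from $v_k$ its Taylor polynomial of degree $m$ at $0$, which is harmonic. For the innermost piece subtract only $v_k(0)$. The result has norm $\|\cdot\|_t\lesssim s_k(t/t_k)^m$ for $t\ge t_k$, and $\|\cdot\|_t\lesssim s_k(t/t_k)^{m+1}$ for $\rho\le t\le t_k$.

Summing over $k$ defines a right inverse $S$ of $\Delta$ such that $S-S_0$ takes values in $\mathcal H_m$. The bounds above show that $e\mapsto S(\cN(w+e)-\cN(w))$ has Lipschitz constant $O(\delta)$ for $|\cdot|_*$.

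Let $H_1$ be the harmonic extension of $(w-w')|_{\partial B_R}$, minus its Taylor polynomial of degree $m$. Then $|H_1|_*\lesssim\|w-w'\|_R$. Solve $e=-H_1+S(\cN(w+e)-\cN(w))$ by contraction, so that $|e|_*\lesssim\|w-w'\|_R$. Then $w+e$ is a solution, and it equals $w'+H$ on $\partial B_R$ for some $H\in\mathcal H_m$. By uniqueness $w+e=w[w'+H]$.
\end{proof}

By (ii), on balls of radius at most $K^2$ every leaf is negligibly close to a true solution. We identify the two below.

\section{An averaging estimate along the leaves}\label{s.averaging}

In this section we show that a perturbation at frequency $1/h\gg K$ can be concentrated along the leaves of only a few slopes.

\begin{proposition}\label{p.averaging}
Let $P$ satisfy \eqref{e.piece}, and put $\Psi^\alpha=P(x,U_j^\alpha)W(DU_j^\alpha)$. For all $\alpha\in G_j$ outside a set of measure $O(K^{-\eta})$,
\[\sum_{|\xi_k|\le1/s}|\widehat{\Psi^\alpha}(k)|^2\le K^{C\eta}(Ks)^{-n}\|P\|_\infty^2\qquad\text{for all }0<s\le K .\]
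\end{proposition}

We normalize $\|P\|_\infty=1$. The bound is trivial for $s\le\sigma$. Split $P$ by a smooth multiplier into a part with $|k_d|\le|k|/5$ and a part with $|k_d|\ge|k|/10$.

For a mode $k$ of the first part, shift $Z$ by $\frac i2\sigma(e,\alpha\cdot e)$, where $e=k'/|k'|$. By (G1), the contribution of this mode to $\Psi^\alpha$ becomes $O(e^{-c\sigma/h})$. The shift changes the Fourier coefficients with $|\xi|\le K$ only by bounded factors. So the first part is negligible, and we may assume $|k_d|\approx1/h$ on the spectrum of $P$.

Define
\[\Lambda=K^{\eta/10},\qquad\kappa=K^{\eta^2},\qquad R_m=\Lambda^m\sigma,\qquad\theta_m=\frac h{\kappa^2R_m},\]
for those $m\ge0$ with $R_m\le K$. We choose $M$ so that $\kappa^{-M}\le K^{-30d}$. We write $X\lessapprox Y$ for $X\lesssim\kappa^CY$.

Let $\varphi_m$ be a standard mollifier on $\R^n$ supported in $B_{R_m/2\kappa}$, and put $g_m=\varphi_0*\cdots*\varphi_m$. For a graph $u$ set
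\[\mathcal M_m[u]=g_m*\big(P(\cdot,u)W(\nabla u)\big).\]
For $Z=(x,t)$, let $N_m^\alpha(Z)$ be the supremum of $|\mathcal M_m[u](x)|$ over the following \emph{competitors} $u$. They are minimal for $a_j$ near $\overline{B(x,R_m)}$. On that ball they satisfy $|\nabla u|<5\delta$, and they differ by less than $h$ from the leaf $y\mapsto U_j^\alpha(y,t+\alpha\cdot(y-x))$. The function $N_m^\alpha$ is bounded, periodic and lower semicontinuous.

\begin{lemma}\label{l.sieve}
Let $\{\alpha_i\}_{i\ge0}\subset G_j$ be $\theta_{m+1}$-separated, with $|\alpha_i-\alpha_0|\le\theta_m$. Then
\[\sum_i\|N_{m+1}^{\alpha_i}\|_{L^2(\T^d)}^2\lessapprox\|N_m^{\alpha_0}\|_{L^2(\T^d)}^2+K^{-10d}.\]
\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition \ref{p.averaging}]
Let $X_m$ be the supremum of $\sum_\alpha\|N_m^\alpha\|_2^2$ over $\theta_m$-separated subsets of $G_j$. Then $X_0\lesssim\theta_0^{-n}\le K^{C\eta}$. Group a $\theta_{m+1}$-separated set around a maximal $\theta_m$-separated subset of itself. The lemma then gives $X_{m+1}\lessapprox X_m+1$. There are at most $20/\eta$ steps, so $X_m\le K^{C_1\eta}$ for all $m$.

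It follows that the slopes with $\|N_m^\alpha\|_2^2>K^{(C_1+1)\eta}\theta_m^n$ are covered by $K^{-\eta}\theta_m^{-n}$ balls of radius $\theta_m$. Remove these balls for every $m$.

Up to a negligible error, $N_m^\alpha$ dominates the convolution of $\Psi^\alpha$ with $g_m$ along the leaves. The multiplier $\hat g_m(\xi_k)$ of this convolution is at least $1/2$ for $|\xi_k|\le1/R_m$. To conclude, take the largest $m$ with $R_m\le s$, for which $\theta_m\le\Lambda/(Ks)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.sieve}]
We omit additive errors $O(K^{-20d})$. Put $R=R_{m+1}$ and $R'=\Lambda^2R$. Fix a base point, which we call $x=0$, and an interval $J$ of heights of length $\Lambda h$. Divide $J$ into intervals $J_l$ of length about $h$. For each $(i,l)$, choose a leaf of slope $\alpha_i$ whose height at $0$ lies in $J_l$, and a competitor $u_{il}$ for that leaf. We work in the chart of $U=U_j^{\alpha_0}$, with $w=0$ a leaf through $J$. Write $N(x,t)$ for the value of $N_m^{\alpha_0}$ at the point $w=t$ over $x$. We will prove
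\begin{equation}\label{e.goal}
h\sum_{i,l}\big|\mathcal M_{m+1}[u_{il}](0)\big|^2\lessapprox\int\varphi_{m+1}(x)\int_{|t|\lesssim\kappa\Lambda h}N(x,t)^2\,dt\,dx .
\end{equation}
The lemma follows by optimizing the choices, summing over $J$, and integrating over the base point.

\emph{Step 1: a family of solutions.} Let $Y^0$ solve $\dv(Q_{qq}\nabla Y^0)=0$ in $B_{R'}$ with boundary values $x$. Here $Q_{qq}$ is evaluated at $w=0$ and $q=0$. Put $Y=Y^0-Y^0(0)$. The linear estimates above give $\|Y^0-x\|_{R'}\lesssim\delta R'$, and so $|\nabla Y|\lesssim K^\gamma$. We also have
\begin{equation}\label{e.Y}
|Y(y)-Y(y')|\ge K^{-\gamma}|y-y'|\qquad\text{for }y,y'\in B_R,\ |y-y'|\ge h .
\end{equation}
To see this, apply the flatness iteration to $b\cdot(Y-Y(y))$, for $b\in\R^n$. At scale $|y-y'|$ it is close to its best linear approximation in $L^2$. The slope of that approximation is linear in $b$ and has size $\gtrsim K^{-\gamma/2}|b|$. So some $b\ne0$ makes the slope parallel to $y-y'$, and this gives \eqref{e.Y}.

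For $z=(t,b)$, let $w_z$ be the solution in $B_{R'}$ with boundary values $t+b\cdot(x-Y^0(0))$. For $\zeta\in\mathcal H_M$, let $w_{z,\zeta}$ be the solution in $B_{R/2}$ with boundary values $w_z+\zeta$. We use the range
\[|t|\lesssim T:=\kappa\Lambda h,\qquad|b|\lesssim b_0:=\frac h{\kappa R_m},\qquad\|\zeta\|_{R/2}\lesssim K^\gamma h .\]
The data have size $O(\Lambda^3h)$, and $\sigma/h\gtrsim\Lambda^{10}$. By Lemma \ref{l.family}(ii) and Cauchy's estimates, the quadratic terms in the parameters are $O(K^{C\gamma}\Lambda^6h^2/\sigma)=o(h)$. Thus, also for complex parameters,
\begin{equation}\label{e.linear}
w_z=t+b\cdot Y+o(h),\qquad w_{z,\zeta}=w_{0,\zeta}+t+b\cdot Y+o(h).
\end{equation}
For real parameters and $|x|\le R/\kappa$, it follows that $w_{z,\zeta}$ oscillates by $o(h)$ on $B(x,R_m)$. It is therefore a competitor, and
\begin{equation}\label{e.parent}
|\mathcal M_m[w_{z,\zeta}](x)|\le N(x,w_{z,\zeta}(x)).
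\end{equation}

\emph{Step 2: approximation of the $u_{il}$.} By Lemma \ref{l.transversal} and Lemma \ref{l.family}(i), the chosen leaves have $\|\cdot\|_{R'}\lesssim K^{2\gamma}\theta_mR'\ll\Lambda^3h$. Apply Lemma \ref{l.family}(iii) with degree $1$ and $\rho=R$. Since $(R/R')^{3/2}=\Lambda^{-3}$, each leaf is within $h$ of some $w_{z_{il}}$ on $B_R$, with $|t_{il}|\ll T$ and $|b_{il}|\ll b_0$.

Next apply parts (i) and (iii) of that lemma to $u_{il}$ and $w_{z_{il}}$, with degree $M$ and $\rho=R/\kappa$. By the choice of $M$, we get $\zeta_{il}$ in the above range such that, up to an omitted error,
\[\mathcal M_{m+1}[u_{il}](0)=f(z_{il},\zeta_{il}),\qquad f(z,\zeta):=\mathcal M_{m+1}[w_{z,\zeta}](0).\]

Use the variables $(t/h,bR/h,\zeta/h)$, and let $d_1$ be their number. By \eqref{e.linear}, $f$ is holomorphic and bounded in a complex $K^{-C\gamma}$-neighborhood of the real range. Since $\gamma$ is chosen after $M$, on cubes of side $\kappa^{-1/d_1}$ the function $f$ is within $K^{-30d}$ of a polynomial of bounded degree. Hence $|f(z_{il},\zeta_{il})|^2$ is at most $C\kappa$ times the integral of $|f|^2$ over a unit cube around that point.

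If two of these cubes meet, the two leaves are within $CK^\gamma h$ of each other on $B_R$. Then $|l-l'|\lessapprox1$. After shifting one leaf so that they meet, Lemma \ref{l.transversal} gives $|\alpha_i-\alpha_{i'}|\lessapprox\theta_{m+1}$. So the cubes have overlap $\lessapprox1$. Let $\chi\ge0$ be a fixed smooth cutoff in $(t/T,b/b_0)$, equal to $1$ on the unit ball. We have shown that
\begin{equation}\label{e.sum}
h\sum_{i,l}|f(z_{il},\zeta_{il})|^2\lessapprox(R/h)^n\sup_\zeta\iint\chi\,|f|^2\,dt\,db .
\end{equation}

\emph{Step 3: orthogonality.} Fix $\zeta$ and write $\mathcal M(x)=\mathcal M_m[w_{z,\zeta}](x)$, so that $f=\int\varphi_{m+1}\mathcal M$. We claim that $\iint\chi\,\mathcal M(x)\mathcal M(x')\,dt\,db$ is negligible when $|x-x'|\ge\kappa^3R_m$.

Expand $P$ in its Fourier modes. Consider modes $k,\tilde k$ and points $y\in B(x,R_m/\kappa)$, $y'\in B(x',R_m/\kappa)$. Put $\omega=k_dU_t(y,\cdot)$ and $\omega'=\tilde k_dU_t(y',\cdot)$, evaluated on the leaf $w=0$. By \eqref{e.linear} and Taylor expansion of $U$, the phase is
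\[\text{a real constant}+(\omega-\omega')t+b\cdot\big(\omega Y(y)-\omega'Y(y')\big)+O(1).\]
The $O(1)$ term and the factors $W$ are bounded and holomorphic in $(t/T,b/b_0)$. The integral is thus $Tb_0^n$ times the Fourier transform of a uniformly smooth, compactly supported function, at the frequency
\[\Xi=\Big(T(\omega-\omega'),\ b_0\big(\omega Y(y)-\omega'Y(y')\big)\Big).\]
Since $b_0|Y(y')|\le T$, inequality \eqref{e.Y} gives $|\Xi|\gtrsim b_0|\omega||Y(y)-Y(y')|\gtrsim\kappa$. This proves the claim.

For each $x$, the points $x'$ with $|x-x'|\le\kappa^3R_m$ carry $\varphi_{m+1}$-mass $\lessapprox\Lambda^{-n}$. Apply Cauchy--Schwarz and \eqref{e.parent}. Then change variables from $t$ to $w_{z,\zeta}(x)$, which has Jacobian $1+o(1)$. We obtain
\[\iint\chi\,|f|^2\,dt\,db\lessapprox\Lambda^{-n}b_0^n\int\varphi_{m+1}(x)\int_{|t|\lesssim T}N(x,t)^2\,dt\,dx .\]
Since $Rb_0/h\le\Lambda$, this and \eqref{e.sum} prove \eqref{e.goal}.
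\end{proof}

\section{Construction of the minimal foliations}\label{s.iteration}

We now carry out the induction of Section \ref{s.local}. Let $G_0$ be the set of $|\alpha|<\delta$ with $|\xi_k|\ge c|k|^{-1/n-\eta}$ for all $k\ne0$. For small $c=c(\delta,\eta)$ we have $|G_0|\ge|B_\delta|/2$. At level $j$ put
\[L=K^{1+3\eta},\qquad\rho_*=L^{1/n+2\eta},\qquad\tau=K^{-1-\ep/2}.\]
Then $|\xi_k|\ge2/\rho_*$ for $0<|k|\le4L$.

\subsection{Morrey estimates along the leaves}
For a periodic function on a strip define
\[\|v\|=L^{-1}\sup|v|+\sup_Z\sup_{1/L\le\rho\le\rho_*}\rho\Big(\fint_{|y|<\rho}\big|v\big(Z+(y,\alpha\cdot y)\big)\big|^2dy\Big)^{1/2}.\]
Let $\Pi$ be a smooth Fourier cutoff that keeps the modes $0<|k|\le L$, and removes $k=0$ and $|k|>2L$. It is convolution with a kernel bounded in $L^1$. With $\Delta_D=D\cdot D$, set $\cI=\Pi D\Delta_D^{-1}$ and $\cT v=\cI(D\cdot v)$.

\begin{lemma}\label{l.morrey}
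On any strip the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|\cT v\|\lesssim\|v\|$.
\item If $w$ is a trigonometric polynomial of degree $2L$ and mean zero, then $\sup|w|\lesssim\|Dw\|\log K$.
\item If $|f|\le|v||v'|$, then $\|\cI f\|\lesssim\|v\|\|v'\|\log K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may cut off the multipliers smoothly at $|\xi|\approx1/\rho_*$. Apart from $\Pi$, the operators are then convolutions along the leaves. Their kernels are bounded by $C|y|^{-n}$ in (i) and by $C|y|^{1-n}$ in (ii) and (iii), and they decay rapidly for $|y|\gg\rho_*$. By Bernstein's inequality, it suffices to estimate the second term of the norm.

Let $\bar s$ be the point of $[1/L,\rho_*]$ nearest to $s$. The $L^2$ average of $v$ over a ball of radius $s$ is $O(\|v\|/\bar s)$. For (i), use Plancherel for the part of $v$ in $B_{2\rho}$, and sum the kernel bound over the outer dyadic shells. For (ii), write $w=\Delta_D^{-1}D\cdot Dw$. The shell $|y|\approx s$ contributes $O(\|Dw\|s/\bar s)$.

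For (iii), normalize $\|v\|=\|v'\|=1$. The contribution of the shell $|y|\approx s$ is pointwise $O(s/\bar s^2)$, and its $L^1$ average over $B_\rho$ is $O(s/\rho^2)$. So its $L^2$ average is $O(s/(\bar s\rho))$. Sum over $s$.
\end{proof}

The condition $\beta>1/n$ enters in the next lemma.

\begin{lemma}\label{l.forcing}
Let $P=a_{j+2}-a_{j+1}$. Suppose that $\alpha$ satisfies the conclusion of Proposition \ref{p.averaging} for each dyadic piece of $P$. Then $\|\cI\cE[U_j,P]\|\le K^{-1-\ep+C\eta}$ on the strip $20\sigma_{j+2}$.
\end{lemma}

\begin{proof}
The first term of \eqref{e.residual} is the divergence of a field of size $K^{-1-\beta+C\eta}$. It contributes at most $C\rho_*K^{-1-\beta+C\eta}\le K^{-1-\ep+C\eta}$.

For the second term, decompose $\cI\partial_t\Psi$, where $\Psi=P(x,U_j)W(DU_j)$, into $O(\log K)$ smooth dyadic parts $V_s$ with $|\xi_k|\approx1/s$. On the real torus, the trivial bound and Proposition \ref{p.averaging} give
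\[\|V_s\|_\infty\le sK^{-\beta+C\eta},\qquad\|V_s\|_2\le sK^{-\beta+C\eta}(Ks)^{-n/2}.\]
The first bound also holds on the strip $\sigma_{j+2}/\eta$. The $L^2$ norm is logarithmically convex in $\operatorname{Im}Z$. So the second bound holds on the strip $20\sigma_{j+2}$, with a larger $C$.

The frequencies $\xi_k$ of $V_s$ are $1/\rho_*$-separated. Hence the integral of $|V_s|^2$ over a ball of radius $\rho_*$ in a leaf is $O(\rho_*^n\|V_s\|_2^2)$. Also $\rho_*^n\le K^{1+C\eta}$. For $\rho\le\rho_*$ we obtain
\[\rho^2\fint_{B_\rho}|V_s|^2\le K^{-2\beta+C\eta}\min\big\{(\rho s)^2,\ (\rho s)^{2-n}K^{1-n}\big\}\le K^{-2\beta-2+2/n+C\eta}.\]
In the last step we took the geometric mean with weights $1-2/n$ and $2/n$. The right side equals $K^{-2-2\ep+C\eta}$.
\end{proof}

\subsection{The inductive step}
Along with (G1)--(G3) we carry the hypothesis
\begin{equation}\label{e.hyp}
\|\cI\cE[U_j,a_{j+1}]\|\le\tau\qquad\text{on the strip }10\sigma_{j+1}.
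\end{equation}

\begin{lemma}\label{l.step}
Suppose that \textup{(G1)--(G3)} and \eqref{e.hyp} hold up to level $j$. Let $G_{j+1}$ be the set of $\alpha\in G_j$ to which Lemma \ref{l.forcing} applies. Then they hold at level $j+1$ on $G_{j+1}$.
\end{lemma}

\begin{proof}
Write $\sigma_+=\sigma_{j+1}$. For a periodic function $w$ put $Z_w=(x,t+w(Z))$ and $v=Dw$. We seek $U_{j+1}=U_j(Z_w)$. By \eqref{e.normal}, for any coefficient $P$,
\begin{equation}\label{e.compose}
\cE[U_{j+1},P]=(1+w_t)\Big(\cE[U_j,P](Z_w)+D\cdot\big(Q_q(Z_w,v)\big)-Q_t(Z_w,v)\Big).
\end{equation}
For any field $V$ we also have
\begin{equation}\label{e.chain}
(D\cdot V)(Z_w)=D\cdot\big(V(Z_w)\big)-V_t(Z_w)\cdot v .
\end{equation}
Finally, suppose $|w|\le\varrho/2$. Cauchy's formula in $t$ bounds $|V(Z_w)|+\varrho|V_t(Z_w)|$ by a constant times the average of $|V|$ over a circle of radius $\varrho$ about $Z$. Hence
\begin{equation}\label{e.cauchy}
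\|V(Z_w)\|+\varrho\|V_t(Z_w)\|\lesssim\|V\|,
\end{equation}
where the last norm is taken on a strip wider by $\varrho$.

\emph{Step 1: the correction.} Take $P=a_{j+1}$ and $V=\cI\cE[U_j,P]$. The residual has mean zero, is polynomially bounded on the strip $20\sigma_+$, and $L\sigma_+=K^{2\eta}$. So $\cE[U_j,P]-D\cdot V$ is negligible on the strip $10\sigma_+$. There \eqref{e.Q} holds with $\sigma_+$ in place of $\sigma$.

Let $w$ range over trigonometric polynomials of degree $2L$ and mean zero, normed by $\|v\|$ on the strip $4\sigma_+$. Consider the map
\[v\mapsto-\cT\big(Q_q(Z_w,v)-v+V(Z_w)\big)+\cI\big(Q_t(Z_w,v)+V_t(Z_w)\cdot v\big).\]
If $\|v\|\le10C_1\tau$, then $|w|\lesssim\tau\log K\ll\sigma_{j+2}$ and $|v|\lesssim L\tau\ll\delta$. By Lemma \ref{l.morrey} and \eqref{e.cauchy}, the image has norm at most
\[C\big(\delta\|v\|+\tau+\sigma_+^{-1}(\|v\|+\tau)\|v\|\log K\big)\le C_1\tau/2,\]
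for a suitable $C_1$. The map is holomorphic, so it is a contraction on the ball of radius $2C_1\tau$. It preserves real functions. Let $w$ be its fixed point.

At the fixed point, the bracket in \eqref{e.compose} has negligible Fourier coefficients for $0<|k|\le L$. It is polynomially bounded on the strip $3\sigma_+$. So on the strip $\sigma_+$ it is a constant plus a negligible term. The left side of \eqref{e.compose} has mean zero, so the constant is negligible as well. The bound on $w$ gives (G2). By Cauchy's estimate it also gives $|\nabla U_{j+1}-\nabla U_j|\le K^{-\ep/4}$. These increments are summable, and (G1) follows.

Property (G3) is trivial unless $|\alpha-\alpha'|\le K_{j+1}^{-B}$. In that case the two fixed point maps, and the two norms, differ by at most $K^{B+C}|\alpha-\alpha'|\le K^{C-1/\eta}$ on the balls above. This is because all divisors are at least $1/K$. By the contraction property, the two functions $w$ differ by at most $K^{B+C}|\alpha-\alpha'|$. Since $K_{j+1}^B=K^{B+1/\eta}$, we get (G3).

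\emph{Step 2: the next forcing term.} Now take $P=a_{j+2}-a_{j+1}$ and $V=\cI\cE[U_j,P]$. Again $\cE[U_j,P]-D\cdot V$ is negligible, now on the strip $20\sigma_{j+2}$. For this coefficient, $|Q_q|\lesssim K^{-1}|q|$ and $|Q_t|\lesssim K^{C\eta}|q|^2$. Put $\tilde V=V(Z_w)+Q_q(Z_w,v)$. By \eqref{e.compose} and \eqref{e.chain}, up to a negligible term,
\[\cE[U_{j+1},P]=D\cdot\big((1+w_t)\tilde V\big)-v_t\cdot\tilde V-(1+w_t)\big(Q_t(Z_w,v)+V_t(Z_w)\cdot v\big).\]
On the strip $10\sigma_{j+2}$, Lemma \ref{l.forcing} and \eqref{e.cauchy} give
\[\|\tilde V\|+\sigma_{j+2}\|V_t(Z_w)\|\le K^{-1-\ep+C\eta},\qquad\|v\|+\sigma_+\|v_t\|\lesssim\tau .\]
The norms of levels $j$ and $j+1$ differ by a factor of at most $K^{C\eta}$. Lemma \ref{l.morrey} at level $j+1$ therefore bounds $\|\cI\cE[U_{j+1},P]\|$ by $K^{-1-\ep+C\eta}$, which is at most $\frac12K_{j+1}^{-1-\ep/2}$. Adding the negligible residual from Step 1 gives \eqref{e.hyp} at level $j+1$.
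\end{proof}

\begin{proof}[Proof of Theorem \ref{t.critical}(ii)]
At level $0$ we have $U_0=t$ and $a_0=1$, and \eqref{e.hyp} holds if $\|a-1\|_{C^{1,\beta}}$ is small. Lemma \ref{l.step} then produces all the levels. By Proposition \ref{p.averaging}, $|G_j\setminus G_{j+1}|\lesssim K_j^{-\eta}\log K_j$. So $G=\bigcap_jG_j$ has positive measure if $K_0$ is large.

For $\alpha\in G$, the functions $U_j$ converge in $C^1$ to some $U$ with $|\nabla U-e_d|\le\delta$. The residuals tend to zero, and $a_j\to a$ in $C^1$. Hence every leaf of $U$ is a weak solution of the minimal surface equation for $a$. By Schauder theory it is a classical solution.
\end{proof}

\end{document}
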